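# Zero sets of Bergman spaces and Heins's problem on maximal Blaschke products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the zero sets of all standard weighted Bergman spaces $A^p_\alpha$ and all growth spaces $A^{-\beta}$ by inequalities of Korenblum type, tested on finite subsets of the circle. There is no gap between necessity and sufficiency. In particular, this describes the critical sets of bounded analytic functions. We also characterize maximal Blaschke products by the hyperbolic areas of the images of Whitney boxes, answering a question of Heins from 1962.

## 1. Introduction

A nonconstant holomorphic map $F:\mathbb D\to\mathbb D$ is *maximal* if its hyperbolic distortion
$$D_hF(z)=\frac{(1-|z|^2)|F'(z)|}{1-|F(z)|^2}$$
dominates that of every self-map whose critical set contains that of $F$. Heins [He] showed that the critical set of any nonconstant self-map is the critical set of a maximal one. Kraus [Kr] proved that maximal maps are Blaschke products. Kraus, Moucha and Roth [KMR] recently showed that this class is stable under forward iteration and under passing to composition factors. We address two more basic questions.

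1. Which sequences are the critical sets of maximal Blaschke products?
2. Which self-maps are maximal? This was asked by Heins [He, §§26, 29]; see also [KR].

Let $m$ be normalized length on $\mathbb T$, write $|I|=m(I)$, and let $dA$ be normalized area. Put
$$y(z)=1-|z|^2,\qquad d\lambda=y^{-2}dA,\qquad \Delta=\partial\bar\partial .$$
For $p>0$, $\alpha>-1$ and $\beta>0$, the spaces $A^p_\alpha$ and $A^{-\beta}$ consist of the holomorphic functions with, respectively,
$$\|f\|^p=\int_{\mathbb D}|f|^py^\alpha dA<\infty,\qquad \|f\|=\sup_{\mathbb D}y^\beta|f|<\infty .$$
Sequences have no limit point in $\mathbb D$ and are counted with multiplicity. A *zero set* is the exact zero sequence of a nonzero function in the space. By [Kr, Theorem 1.1], the critical sets of nonconstant self-maps are exactly the zero sets of $A^2_1$. So Question 1 is a case of the zero set problem for Bergman spaces.

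### Previous results

The zero set problem goes back to Horowitz [Ho] and Korenblum [Ko]. For a finite set $E\subset\mathbb T$ with complementary arcs $I$, Korenblum compared the entropy $\kappa(E)=\sum|I|\log(e/|I|)$ with the Blaschke sum $\Sigma(E)$ of the zeros in the union of Stolz angles with vertices in $E$.

The sharpest results of this kind are due to Seip [S]; see [HKZ, Chapter 4]. For $A^{-\beta}$, the bound $\Sigma\le\beta\kappa+O(1)$ is sufficient and the bound $\Sigma\le\beta\kappa+O(1+\log\kappa)$ is necessary. For $A^p_\alpha$ these conditions leave the critical density $(1+\alpha)/p$ undecided, and no geometric characterization has been available (see [LZ]).

Exact criteria of an implicit kind are known. Luecking's [L] asks for the existence of a suitable harmonic function. Khabibullin's criteria for $A^{-\beta}$ [Kh] test against general Jensen measures or Green functions. For the Fock space, Hou and Ma [HM] recently gave an entropy criterion ranging over general probability densities with two vanishing moments.

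On Question 2, Heins gave some necessary and some sufficient topological conditions. Ivrii [I1] treated inner functions with derivative in the Nevanlinna class, and in [I2] he parametrized all inner functions by singly generated invariant subspaces of $A^2_1$. Ivrii and Nicolau [IN] studied a subclass defined by a uniform lower bound on hyperbolic areas. I know of no earlier characterization of all maximal maps by their mapping properties.

### New results

Let $\mathcal D_n$ be the set of half-open dyadic arcs of length $2^{-n}$, and let $\mathcal D=\bigcup_{n\ge2}\mathcal D_n$. A finite partition $\mathcal P\subset\mathcal D$ of $\mathbb T$ determines an ideal hyperbolic polygon containing $0$. Its sides are the geodesics $\Gamma_I$ joining the endpoints of the arcs $I\in\mathcal P$.

Let $g_{\mathcal P}$ be the Green function of this polygon with singularity $\log(1/|z|)$ at $0$, extended by zero. Let $\omega_{\mathcal P}$ be its harmonic measure at $0$. Write $\omega_{\mathcal P}(I)=\omega_{\mathcal P}(\Gamma_I)$ for $I\in\mathcal P$, and $\omega_{\mathcal P}(I)=0$ for other $I\in\mathcal D$.

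**Theorem A.** *Let $Z$ be a sequence in $\mathbb D\setminus\{0\}$.*

*(i) $Z$ is a zero set for $A^{-\beta}$ if and only if there is a constant $C_Z$ such that, for all $\mathcal P$,*
$$\sum_{a\in Z}g_{\mathcal P}(a)\le\beta\sum_I\omega_{\mathcal P}(I)\log\frac1{|I|}+C_Z .$$

*(ii) $Z$ is a zero set for $A^p_\alpha$ if and only if there is a constant $C_Z$ such that*
$$p\sum_{a\in Z}g(a)\le\sum_I\omega(I)\log\frac{\omega(I)}{|I|^{2+\alpha}}+C_Z$$
*for all finite convex combinations $(g,\omega)$ of the pairs $(g_{\mathcal P},\omega_{\mathcal P})$.*

*Up to an additive error depending only on the space, the best $C_Z$ equals $\inf p\log(\|f\|/|f(0)|)$, taken over all $f$ with zero set $Z$. Here $p=1$ in case (i).*

Zeros at the origin are irrelevant, since one can multiply or divide by $z$.

There is also a version with elementary weights. For a finite nonempty $E\subset\mathbb T$ with complementary arcs $I$, put
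$$M_E(z)=\sum_I|I|\int_I\frac{dm(\zeta)}{|\zeta-z|^2},\qquad W_E(z)=\frac{1-|z|^2}{1+M_E(z)} .$$
Here $M_E$ is a Marcinkiewicz integral, and $1/(1+M_E)$ replaces the indicator function of Korenblum's union of Stolz angles.

**Theorem B.** *Let $Z$ be a sequence in $\mathbb D$.*

*(i) $Z$ is a zero set for $A^{-\beta}$ if and only if there is a constant $C_Z$ such that, for all $E$,*
$$\sum_{a\in Z}W_E(a)\le2\beta\int_{\mathbb D}W_E\,d\lambda+C_Z .$$

*(ii) $Z$ is a zero set for $A^p_\alpha$ if and only if there is a constant $C_Z$ such that*
$$\frac p2\sum_{a\in Z}W(a)\le\int_{\mathbb D}\rho\log\frac{\rho}{y^\alpha}\,dA+C_Z$$
*for all finite convex combinations $W$ of the functions $W_E$. Here $\rho=1+\Delta W$, which is a probability density.*

Like Korenblum's condition, these criteria are uniform inequalities over an infinite family of finite configurations. With Kraus's theorem they answer Question 1.

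**Corollary 1.** *A sequence is the critical set of a nonconstant bounded analytic function, equivalently of a maximal Blaschke product, if and only if it satisfies B(ii) with $p=2$ and $\alpha=1$. After deleting the origin, one may use A(ii) instead.*

For Question 2, define for $I\in\mathcal D$
$$Q_I=\{z\neq0:\ z/|z|\in I,\ y(z)\le4|I|\},\qquad T_I=\{z\in Q_I:\ y(z)>2|I|\},$$
and
$$a_I=\int_{T_I}\frac{|F'|^2}{(1-|F|^2)^2}\,dA .$$
Thus $a_I$ is the hyperbolic area of $F(T_I)$, counted with multiplicity.

**Theorem C.** *For a nonconstant holomorphic $F:\mathbb D\to\mathbb D$ the following are equivalent.*

*(a) $F$ is a maximal Blaschke product.*

*(b) For every nonzero finite positive measure $\sigma$ on $\mathbb T$,*
$$\sum_{I\in\mathcal D,\ I\ni\zeta}a_I\,e^{\sigma(I)/|I|}=\infty\quad\text{for }\sigma\text{-almost every }\zeta .$$

*(c) For every such $\sigma$,*
$$\sum_{I\in\mathcal D}|I|\,a_I\big(e^{\sigma(I)/|I|}-1\big)=\infty .$$

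For $\sigma=m$, condition (b) is a dyadic form of the area criterion for inner functions of González and Nicolau [GN]. The following consequences of (b) are immediate.

**Corollary 2.** *$F$ is a maximal Blaschke product in each of these cases.*

1. *$\sum_{I\ni\zeta}a_I=\infty$ for every $\zeta\in\mathbb T$.*
2. *Every point of $\mathbb T$ has a neighbourhood in which $D_hF\ge c\,D_hG$, where $c>0$ and the maximal Blaschke product $G$ may depend on the point.*

Since $D_hA_2\ge D_h(A_1\circ A_2)$, the second case contains the new implication in [KMR, Theorem 1.3].

Necessity in Theorems A and B comes from Jensen's formula. The main new step is the balancing lemma of Section 3. From a finite zero set it produces a function of bounded norm, together with partitions on which the necessary inequality is attained up to a constant. The proof of Theorem C does not use this lemma.

## 2. Local estimates

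In Sections 2–5, implied constants depend only on the space unless stated otherwise. Put
$$\varphi_w(z)=\frac{w-z}{1-\bar wz},\qquad \delta(w,z)=y(\varphi_w(z))=\frac{y(w)y(z)}{|1-\bar wz|^2}.$$
The function $\delta$ is Möbius invariant. It changes by a bounded factor when either point moves a bounded hyperbolic distance.

The boxes $T_I$ partition $\mathbb D\setminus\{0\}$, have bounded hyperbolic diameter, and satisfy $\lambda(T_I)=1/4$. Fix $z_I\in T_I$, and put $\delta_I=\delta(z_I,\cdot)$ and $k_I=|\varphi_{z_I}'|^2=\delta_I^2/y^2$. Then $k_I$ is a probability density, and
$$\frac{|I|}{y}\lesssim\frac1{\delta_I},\qquad k_I(z)\asymp\frac{|I|^2}{(|I|+\operatorname{dist}(z,I))^4},\qquad\int k_I\log\frac e{\delta_I}\,dA=2. \tag{1}$$
The standard kernel estimate [HKZ, Theorem 1.7] gives, for $s\ge0$ and $\ell>\max(1,s)$,
$$\sum_I|I|^s\delta_I(w)^\ell\asymp\int y^s\,\delta(w,\cdot)^\ell\,d\lambda\lesssim y(w)^s. \tag{2}$$

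We treat both kinds of space together. For a nonnegative family $t=(t_I)_{I\in\mathcal D}$, use the following notation.

- In the *Bergman case*: $\gamma=1+\alpha$, $\ N(t)=\sum_I|I|t_I$, and $S_I=\sum_{I'\supseteq I}t_{I'}$.
- In the *growth case*: $p=1$, $\ \gamma=\beta$, $\ N(t)=\sup_It_I$, and $S_I=\max_{I'\supseteq I}t_{I'}$.

Let $L=\gamma+2$. For a nonzero $f$ in the space, define
$$t_I=|I|^\gamma\sup_{T_I}|f|^p,\qquad t_I^*=|I|^\gamma\sup_{\mathbb D}|f|^p\delta_I^L,\qquad u_I=\log\frac{|I|^\gamma|f|^p}{t_I}.$$
Note that $t_I^*/t_I\gtrsim1$. We write $u^-=\max(-u,0)$.

**Lemma 1.** $\|f\|^p\asymp N(t)\asymp N(t^*)$.

*Proof.* Clearly $\|f\|^p\lesssim N(t)\lesssim N(t^*)$. In the growth case, $\delta_I^L\le\delta_I^\gamma\lesssim(y/|I|)^\gamma$ gives $t_I^*\lesssim\|f\|$. In the Bergman case, the sub-mean inequality on hyperbolic discs of radius one gives
$$t_I^*\lesssim|I|^\gamma\int|f|^p\delta_I^L\,d\lambda .$$
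Multiply by $|I|$ and sum, using (2) with $s=\gamma+1$. ∎

**Lemma 2.** *The following hold for every $I\in\mathcal D$.*

*(a) $\int u_I^-k_I\,dA\lesssim t_I^*/t_I$.*

*(b) If $I\in\mathcal P$, then*
$$\omega_{\mathcal P}(I)\le\int_{\Gamma_I}\log\frac e{\delta_I}\,d\omega_{\mathcal P}\lesssim|I|,\qquad\int_{\Gamma_I}u_I^-\,d\omega_{\mathcal P}\lesssim|I|\frac{t_I^*}{t_I}.$$

*(c) Suppose $f$ is continuous on $\overline{\mathbb D}$, and let $b_I$ be the supremum of $|I|^\gamma|f|^p$ on the middle third of $I$. Then $t_I\lesssim b_I^\theta(t_I^*)^{1-\theta}$ for an absolute $\theta\in(0,1)$.*

*Proof.* The subharmonic function $u_I$ vanishes at some $w\in\overline{T_I}$, and
$$u_I\le\log(t_I^*/t_I)+L\log(1/\delta_I). \tag{3}$$

(a) Put $v=u_I\circ\varphi_w$. Since $v(0)=0$, the sub-mean inequality and (3) give $\int v^-dA\le\int v^+dA\lesssim t_I^*/t_I$. Now use $k_I\asymp|\varphi_w'|^2$.

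(b) Choose an automorphism $\psi$ mapping $(-1,1)$ onto $\Gamma_I$ and a point $ir$, $r>0$, to $0$. Then $\psi(0)$ is the point of $\Gamma_I$ nearest the origin. Hence $r\ge\sqrt2-1$, $\ 1-r\asymp|I|$, and $\psi^{-1}(\overline{T_I})\subset\{|z|\le r_0\}$ for an absolute $r_0<1$.

By domain monotonicity, the pullback of $\omega_{\mathcal P}|_{\Gamma_I}$ is at most the harmonic measure of the upper half-disc at $ir$. On $(-1,1)$ the latter has density
$$\frac{r(1-r^2)(1-x^2)}{\pi(x^2+r^2)(1+r^2x^2)}\lesssim|I|(1-x^2).$$
Since $\delta_I\circ\psi\asymp y$, this proves the first assertion.

For the second, put $v=u_I\circ\psi$ and $w'=\psi^{-1}(w)$. By (3), $v\le A+L\log(1/y)$ with $0<A\lesssim t_I^*/t_I$. Fix a horodisc $D$ at $1$ containing $\{|z|\le r_0\}$. On $D$ we have $y\ge c|1-z|^2$. Therefore
$$s=A-L\log\big(c|1-z|^2\big)-v$$
is superharmonic on $D$, with $s\ge v^-$ and $s(w')\lesssim t_I^*/t_I$.

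Every nonnegative superharmonic function $s$ on $D$ satisfies
$$\int_0^1s(x)(1-x)\,dx\lesssim s(w').$$
To see this, rescale $D$ to the unit disc and use the Riesz representation. For $w'$ in a fixed compact set, the Green and Poisson kernels satisfy
$$\int_{-1}^1(1-x^2)G(x,a)\,dx\lesssim1-|a|\lesssim G(w',a),\qquad(1-x^2)P(x,\zeta)\le4\lesssim P(w',\zeta).$$
The same argument at $-1$ completes (b).

(c) The image of the middle third of $I$ under $\varphi_w$ contains a closed arc $\Gamma$ of fixed small length. Let $D$ be the interior of the convex hull of $\Gamma\cup\{|z|\le1/2\}$. Up to rotation, this is a fixed domain. Let $\theta$ be the harmonic measure of $\Gamma$ in $D$ at $0$.

By convexity, harmonic measure has bounded density, so $\log(1/y)$ is integrable over $\partial D\setminus\Gamma$. The sub-mean inequality for $u_I\circ\varphi_w$ and (3) now give
$$0\le\theta\log(b_I/t_I)+(1-\theta)\log(t_I^*/t_I)+C.\qquad∎$$

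## 3. The balancing lemma

**Lemma 3.** *For every finite sequence $Z\subset\mathbb D$ there are an integer $n$ and a function $f$, holomorphic near $\overline{\mathbb D}$ and with zero set exactly $Z$, such that*
$$N(t^*)\lesssim1\qquad\text{and}\qquad S_J\ge1\ \text{ for all }J\in\mathcal D_n .$$
*The implied constant does not depend on $Z$.*

*Proof.* Let $B$ be the Blaschke product with zeros $Z$. Choose $\varepsilon=2^{-n}$, $n\ge2$, so small that $|B|\ge1/2$ where $y\le4\varepsilon$. For $J\in\mathcal D_n$ put
$$\chi_J(z)=\varepsilon^{-\gamma}\Big(\frac{\varepsilon}{|1-\bar z_Jz|}\Big)^L .$$
For a nonzero vector $x=(x_J)_{J\in\mathcal D_n}$ with nonnegative entries, let $O_x$ be the outer function with
$$|O_x|^p=\sum_Jx_J\chi_J\quad\text{on }\mathbb T .$$
This boundary modulus is positive and real analytic, so $O_x$ is holomorphic and zero-free near $\overline{\mathbb D}$. Put $O_0=0$.

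Let $t_I(x)$ and $S_J(x)$ be the quantities associated with $BO_x$. They are continuous in $x$, including at $x=0$. Since $\log\chi_J$ is harmonic, $|O_x|^p\ge x_J\chi_J$ throughout $\mathbb D$. Evaluating at $z_J$ gives
$$S_J(x)\ge t_J(x)\ge c\,x_J, \tag{4}$$
where $c>0$ depends only on the space.

*Choice of $x$.* Apply Brouwer's theorem to the self-map of the cube $[0,1/c]^{\mathcal D_n}$ given by
$$x_J\longmapsto\min\{1/c,\ \max\{0,\ x_J+1-S_J(x)\}\}.$$
At a fixed point, $S_J<1$ would force $x_J=1/c$, contradicting (4). Likewise $S_J>1$ forces $x_J=0$. Thus $f=BO_x$ satisfies
$$S_J\ge1\ \text{ for all }J,\qquad S_J=1\ \text{ whenever }x_J>0. \tag{5}$$
In particular $x\ne0$, so $f$ has zero set $Z$.

*The norm estimate.* We split $\mathcal D$ into three classes.

Call $I$ *active* if it contains some $J\in\mathcal D_n$ with $x_J>0$. The active arcs containing a given point are nested, so they all contain one such $J$. By (5), the sum of their $t_I$ (in the growth case, the maximum) is at most $1$. Hence the active arcs contribute at most $1$ to $N(t)$.

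Next consider arcs with $|I|<\varepsilon$. Since $\sum_J\chi_J\lesssim\varepsilon^{-\gamma}$ on $\mathbb T$, we have $|f|^p\lesssim\varepsilon^{-\gamma}$. So $t_I\lesssim(|I|/\varepsilon)^\gamma$, and these arcs contribute $O(1)$.

Finally let $I$ be inactive with $|I|\ge\varepsilon$. Every $J$ with $x_J>0$ lies at distance $\gtrsim|I|$ from the middle third of $I$. Therefore
$$b_I\lesssim(|I|/\varepsilon)^\gamma(\varepsilon/|I|)^{L-1}=\varepsilon/|I| .$$
So $N(b)\lesssim1$ when $b$ is restricted to this class. By Lemma 2(c) and Hölder's inequality, the class contributes $O(N(t^*)^{1-\theta})$.

With Lemma 1 we obtain $N(t^*)\le C+CN(t^*)^{1-\theta}$. Since $f$ is bounded, $N(t^*)$ is finite, and so $N(t^*)\lesssim1$. ∎

**The stopping partitions.** For this $f$ and $0<s\le1$, let $\mathcal P_s$ consist of the maximal arcs $I\in\mathcal D$ with $S_I\ge s$. It is a partition of $\mathbb T$ into arcs of length at least $2^{-n}$, so only finitely many different partitions occur.

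In the growth case,
$$t_I\ge1\quad\text{for }I\in\mathcal P_1. \tag{6}$$
In the Bergman case, $I\in\mathcal P_s$ means $S_I-t_I<s\le S_I$. Hence
$$\int_0^1\mathbf 1_{\{I\in\mathcal P_s\}}\,ds\le t_I. \tag{7}$$

## 4. Proof of Theorem A

**Necessity.** Let $f$ have zero set $Z$. Then
$$p\log|f(0)|+p\sum_{a\in Z}g_{\mathcal P}(a)\le\int\log|f|^p\,d\omega_{\mathcal P}. \tag{8}$$
If $f$ is holomorphic near $\overline{\mathbb D}$, this is the Poisson–Jensen formula and equality holds. In general, apply that formula to $f(rz)$ and use Fatou's lemma on both sides as $r\to1$. This is legitimate because $\log|f(rz)|\le C_f\log(e/y(z))$, which is $\omega_{\mathcal P}$-integrable by (1) and Lemma 2(b).

By the definition of $t_I^*$ and Lemma 2(b), the right side of (8) is at most
$$\sum_I\omega_{\mathcal P}(I)\log\frac{t_I^*}{|I|^\gamma}+C .$$
In the growth case, $t_I^*\lesssim\|f\|$ gives (i). In the Bergman case, take convex combinations. Jensen's inequality and Lemma 1 give
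$$\sum_I\omega(I)\log\frac{|I|t_I^*}{\omega(I)}\le\log N(t^*)\le p\log\|f\|+C,$$
and (ii) follows. In both cases we may take $C_Z=p\log(\|f\|/|f(0)|)+C$.

**Sufficiency.** First let $Z$ be finite, and take $f$ from Lemma 3. Equality holds in (8), so Lemma 2(b) yields
$$p\log|f(0)|+p\sum_{a\in Z}g_{\mathcal P}(a)\ge\sum_I\omega_{\mathcal P}(I)\log\frac{t_I}{|I|^\gamma}-C\sum_{I\in\mathcal P}|I|\frac{t_I^*}{t_I}. \tag{9}$$

In the growth case take $\mathcal P=\mathcal P_1$. By (6) and $N(t^*)\lesssim1$, the right side of (9) is at least $\beta\sum_I\omega_{\mathcal P}(I)\log(1/|I|)-C$.

In the Bergman case take the finite convex combination
$$(g,\omega)=\int_0^1(g_{\mathcal P_s},\omega_{\mathcal P_s})\,ds$$
and integrate (9) in $s$. By (7), the error term integrates to at most $CN(t^*)\lesssim1$. By (7) and Lemma 2(b), $\omega(I)\lesssim|I|t_I$. Therefore
$$p\log|f(0)|+p\sum_{a\in Z}g(a)\ge\sum_I\omega(I)\log\frac{\omega(I)}{|I|^{2+\alpha}}-C .$$

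In either case the hypothesis gives $p\log|f(0)|\ge-C_Z-C$, while $\|f\|\lesssim1$.

Now let $Z$ be infinite. Since $g_{\mathcal P}\ge0$, its finite initial segments satisfy the hypothesis with the same $C_Z$. The corresponding functions form a normal family. Any locally uniform limit of a subsequence satisfies the same two bounds, so it is a nonzero element of the space. By Hurwitz's theorem, its zero set is exactly $Z$. This also proves the statement about the best constant. ∎

**A test using single polygons.** Put $\kappa_{\mathcal P}=\sum_I\omega_{\mathcal P}(I)\log(1/|I|)$. For $A^p_\alpha$, the condition
$$p\sum_{a\in Z}g_{\mathcal P}(a)\le(1+\alpha)\kappa_{\mathcal P}-c\log\kappa_{\mathcal P}+O(1)$$
is necessary when $c=0$ and sufficient when $c>1$.

Necessity follows from $\omega_{\mathcal P}(I)\lesssim|I|$. For sufficiency, note that $\sum_I|I|\log^{-c}(1/|I|)<\infty$. If $\omega=\sum_jc_j\omega_{\mathcal P_j}$ is a convex combination, two applications of Jensen's inequality give
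$$\sum_I\omega(I)\log\frac{\omega(I)}{|I|}\ge-c\sum_I\omega(I)\log\log\frac1{|I|}-O(1)\ge-c\sum_jc_j\log\kappa_{\mathcal P_j}-O(1).$$
So the condition implies A(ii).

## 5. Proof of Theorem B

**Lemma 4.** *The function $\rho_E=1+\Delta W_E$ is a probability density. With $d_I=\operatorname{dist}(z,I)$ and the sum taken over the complementary arcs of $E$,*
$$\rho_E(z)\lesssim\sum_I\frac{|I|^3}{(|I|+d_I)^4}. \tag{10}$$
*Moreover, if $f$ is a nonzero element of the space with zero set $Z$, then*
$$\sum_{a\in Z}W_E(a)=\int(\rho_E-1)\log|f|^2\,dA,\qquad\int W_E\,d\lambda=\int\rho_E\log\frac1y\,dA-1. \tag{11}$$

*Proof.* Write $M=M_E=\sum_IM_I$, with one term for each arc. The function $h=yM$ is harmonic and $W_E=y^2/(y+h)$. Since $\Delta y=-1$, differentiation gives
$$\rho_E=\frac{M^2}{(1+M)^2}+\frac{2y|\partial M|^2}{(1+M)^3}>0. \tag{12}$$
From the definition of $M_I$,
$$M_I\asymp\frac{|I|^2}{d_I(d_I+|I|)},\qquad|\partial M_I|\le\frac{M_I}{d_I},\qquad\sum_I\frac{yM_I}{|I|}=1 .$$
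By Cauchy–Schwarz, $y|\partial M|^2\le\sum_I|I|M_I/d_I^2$. So the second term of (12) is at most
$$\sum_I\frac{2|I|M_I}{d_I^2(1+M_I)^3}.$$
The summand is $O(|I|^3/d_I^4)$ if $d_I\ge|I|$, and $O(1/|I|)$ if $d_I<|I|$.

The first term of (12) is at most $1$, which suffices if some $d_I<|I|$. Otherwise it is at most
$$M^2\lesssim\Big(\sum_I|I|^2/d_I^2\Big)^2\le\sum_I|I|^3/d_I^4 .$$
This proves (10).

For fixed $E$, the harmonic function $h$ lies between two positive constants. Hence $W_E=O(y^2)$, $\nabla W_E=O(y)$ and $\Delta W_E=O(1)$, with constants depending on $E$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The test functions $\chi(y/\eta)W_E$ increase to $W_E$ as $\eta\downarrow0$, and their Laplacians are uniformly bounded. Consequently, for every subharmonic $u\in L^1(dA)$,
$$\int W_E\,\Delta u\,dA=\int(\rho_E-1)u\,dA,$$
where $\Delta u\,dA$ is understood as a measure.

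Apply this to $u=1$, $u=\log(1/y)$ and $u=\log|f|^2$. The last function is integrable because it is subharmonic and bounded above by $C_f\log(e/y)$. ∎

**Necessity.** Part (i) follows from (11) and $\log|f|\le\log\|f\|+\beta\log(1/y)$. For (ii), take convex combinations in (11) and use Jensen's inequality in the form
$$\int\rho\log\frac{y^\alpha|f|^p}{\rho}\,dA\le p\log\|f\| .$$

**Sufficiency.** Let $Z$ be finite and take $f$ from Lemma 3. Let $E_s$ be the set of endpoints of the arcs in $\mathcal P_s$. By (1) and (10),
$$\rho_{E_s}\lesssim\sum_{I\in\mathcal P_s}|I|k_I .$$
We claim that
$$\int\log|f|\,dA\ge-C', \tag{13}$$
where $C'$ depends only on $C_Z$ and the space.

In the growth case, (1) and (6) give $\log^+(1/(y^\beta|f|))\lesssim\log(e/\delta_I)+u_I^-$ for each $I\in\mathcal P_1$. By Lemma 2(a),
$$\int\rho_{E_1}\log\frac1{y^\beta|f|}\,dA\le C\sum_{I\in\mathcal P_1}|I|\frac{t_I^*}{t_I}\le C .$$
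Together with (11) and the hypothesis, this gives (13).

In the Bergman case take $W=\int_0^1W_{E_s}\,ds$. By (7), $\rho\le CR$, where
$$R=\sum_{|I|\ge2^{-n}}r_I,\qquad r_I=|I|t_Ik_I .$$
For each of these arcs $I$ we have the factorization
$$\frac{R}{y^\alpha|f|^p}=\frac{R\,\delta_I^2}{r_I}\cdot\Big(\frac{|I|}y\Big)^{1+\gamma}\cdot e^{-u_I}.$$
Using $\log^+x\le x$ on the first factor, we get
$$\log^+\frac{\rho}{y^\alpha|f|^p}\lesssim\frac{R\,\delta_I^2}{r_I}+\log\frac e{\delta_I}+u_I^- .$$
Multiply by $r_I$, sum over $I$, and integrate. By (2), $\sum_I\delta_I^2\lesssim1$. With (1) and Lemma 2(a) we obtain
$$\int\rho\log^+\frac{\rho}{y^\alpha|f|^p}\,dA\lesssim N(t)+N(t^*)\lesssim1 .$$
By (11) and the hypothesis,
$$\int\log|f|^p\,dA=\int\rho\log|f|^p\,dA-\frac p2\sum_{a\in Z}W(a)\ge-C-C_Z .$$
This proves (13).

For infinite $Z$, pass to a limit over initial segments as in Section 4. The functions involved satisfy $\log|f|\le C\log(e/y)$ uniformly, so (13) passes to the limit by Fatou's lemma. The limit is therefore nonzero, and Hurwitz's theorem shows that its zero set is $Z$. ∎

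## 6. Proof of Theorem C

In this section constants may depend on $F$ and $\sigma$. Put
$$q=(D_hF)^2\le1,\qquad\Lambda=\frac q{y^2}=\frac{|F'|^2}{(1-|F|^2)^2}.$$
Then $a_I=\int_{T_I}q\,d\lambda$, and $\Delta\log\Lambda=2\Lambda$ off the critical set. We use two published results.

**Maximal metrics** ([He], [Kr]; see [KR, Section 2]). There is a maximal Blaschke product $B$ with the same critical set as $F$. Its pseudometric $|B'|/(1-|B|^2)$ dominates every conformal pseudometric with this zero set and curvature at most $-4$. In particular:

(H) *If $F$ is maximal and $v\in C^\infty(\mathbb D)$ satisfies $\Delta v\ge2\Lambda(e^v-1)$, then $v\le0$.*

Indeed, the inequality says that $(\Lambda e^v)^{1/2}|dz|$ has curvature at most $-4$.

**Ancona's theorem** [A]. Let $V\ge0$ be smooth and bounded, and let $\mathcal G$ be the Green function of $y^2\Delta-V$ with respect to $\lambda$. This operator on the hyperbolic plane is weakly coercive, because $(y^2\Delta+\frac14)y^{1/2}\le0$. Ancona's results give the following.

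- The limits $\mathcal K_\zeta(z)=\lim_{w\to\zeta}\mathcal G(z,w)/\mathcal G(0,w)$ exist for $\zeta\in\mathbb T$. Every positive solution equals $\int\mathcal K_\zeta\,d\sigma(\zeta)$ for a finite positive measure $\sigma$.
- $\mathcal G(0,w)\le C\,\mathcal G(0,z)\,\mathcal G(z,w)$ whenever $z$ lies on the segment $[0,w]$ at hyperbolic distance at least $1$ from both ends.

Applying this theory to a semilinear equation by freezing its potential is an idea used, for example, by Marcus [M].

### (b) implies (c)

Since $xe^{x/2}\le e^x-1$ for $x\ge0$,
$$\int\sum_{I\ni\zeta}a_Ie^{\sigma(I)/(2|I|)}\,d\sigma(\zeta)\le\sum_I|I|a_I\big(e^{\sigma(I)/|I|}-1\big).$$
The left side is infinite by (b), applied to $\sigma/2$.

### (c) implies (a)

Suppose $F$ is not maximal, and let $B$ be as above. Then $v=2\log(D_hB/D_hF)$ is smooth, nonnegative and not identically zero. It satisfies
$$y^2\Delta v=Vv,\qquad V=2q\,\frac{e^v-1}v,\qquad0\le V\le2qe^v\le2 .$$
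By the strong maximum principle, $v>0$. Write $v=\int\mathcal K_\zeta\,d\sigma$ with $\sigma\ne0$, and put $\phi=\mathcal G(0,\cdot)$. Then
$$\phi\le\log|z|^{-2},\qquad\int\phi V\,d\lambda\le1 .$$
The first inequality holds because $V\ge0$. The second follows from the Riesz decomposition of the supersolution $1$.

Ancona's inequality gives $\phi\,\mathcal K_\zeta\gtrsim1$ on the radius to $\zeta$, at hyperbolic distance at least $1$ from the origin. By Harnack's inequality the same holds on $T_I$ whenever $\zeta\in I$ and $|I|\le1/8$. For such $I$, integration over $\zeta\in I$ gives
$$\sigma(I)\lesssim\phi v\lesssim|I|v\quad\text{on }T_I .$$
Multiply $\sigma$ by a small constant, so that $\sigma(I)\le\phi v$ and $\sigma(I)/|I|\le v/2$ on these boxes. There
$$|I|\big(e^{\sigma(I)/|I|}-1\big)q\le\sigma(I)e^{v/2}q\le\phi\,q\,ve^{v/2}\lesssim\phi V,$$
because $v^2e^{v/2}\lesssim e^v-1$. Integrating over $T_I$ with respect to $\lambda$ and summing shows that the series in (c) converges. So (c) fails.

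### (a) implies (b)

Suppose (b) fails for $\sigma$. We construct a function that contradicts (H).

There is a compact set $K$ with $\sigma(K)>0$ on which the series in (b) is bounded. If $m(K)=0$, replace $\sigma$ by the singular measure $\sigma|_K$. If $m(K)>0$, replace it by $2m|_K$. In either case the series remains bounded on $K$.

Let $P[\sigma]$ be the Poisson integral of $\sigma$, and let $\sigma^*$ be its uncentred Hardy–Littlewood maximal function. By the weak type inequality, $\log(e+\sigma^*)\in L^1(m)$. Define
$$\psi=\frac{\sigma(I)}{|I|}\ \text{ on }T_I,\qquad\tau=qe^\psi,\qquad\tilde\tau(z)=\int\tau(w)\,\delta(z,w)^3\,d\lambda(w).$$

**Step 1. We have**
$$\int_{\{P[\sigma]>1\}}\tilde\tau\,y\,d\lambda<\infty. \tag{14}$$

Let $\Omega$ be the union of the $T_I$ with $I\cap K\ne\emptyset$. The rest of $\mathbb D\setminus\{0\}$ is the disjoint union of the boxes $Q_J$, where $J$ runs over the maximal arcs of $\mathcal D$ that miss $K$. On these boxes $\tau\le1$.

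The integrals $\int_{T_I}\tau\,d\lambda=a_Ie^{\sigma(I)/|I|}$ are uniformly bounded, so $\tilde\tau$ is bounded by (2). Also
$$\int_\Omega\tau y\,d\lambda\le4\int_{\mathbb T}\sum_{I\ni\zeta,\ I\cap K\ne\emptyset}a_Ie^{\sigma(I)/|I|}\,dm(\zeta)<\infty, \tag{15}$$
because the arcs in any finite part of the inner sum share a point of $K$.

We first treat the part of (14) outside $\Omega$. Let $z=r\zeta\in Q_J$, and let $d(\zeta)$ be the distance from $\zeta$ to the endpoints of $J$. Since $\sigma(J)=0$,
$$P[\sigma](z)\lesssim y(z)\,\sigma^*(\zeta)/d(\zeta).$$
So $P[\sigma](z)>1$ forces $d(\zeta)/\sigma^*(\zeta)\lesssim y(z)\le4|J|$. As $y\,d\lambda=dm\,dy/y$, this part of (14) is at most
$$C\sum_J\int_J\log^+\frac{C|J|\sigma^*(\zeta)}{d(\zeta)}\,dm(\zeta)<\infty .$$

It remains to bound $\int_\Omega\tilde\tau y\,d\lambda$. In the integral defining $\tilde\tau$, the points $w\in\Omega$ make a finite contribution, by Fubini's theorem, (2) and (15).

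For $w\in Q_J$ and $z\notin Q_J$, put $d=\operatorname{dist}(z,J)$. Then $d$ is comparable to the distance from $z$ to the nearer endpoint of $J$. Moreover $y(z)\le2d$ and $|1-\bar wz|\gtrsim d+|w-z|+y(w)$. Therefore
$$\frac1{y(z)}\int_{Q_J}\delta(z,w)^3d\lambda(w)=y(z)^2\int_{Q_J}\frac{y(w)\,dA(w)}{|1-\bar wz|^6}\lesssim\min\Big(\frac1d,\frac{|J|^3}{d^4}\Big).$$
The area integral of the right side over $z\notin Q_J$ is $O(|J|)$. Summing over $J$ proves (14).

**Step 2. There is a harmonic function $h$ with**
$$\emptyset\ne\{h>0\}\subset\{P[\sigma]>1\},\qquad qe^h\lesssim\tilde\tau. \tag{16}$$

Fix $z\in T_I$ with $q(z)>0$. For $R\ge1$, the measure
$$d\nu=R^{-1}\delta(z,\cdot)^{1+1/R}\,d\lambda$$
is a probability measure, and $\int\log(1/\delta(z,\cdot))\,d\nu=R$. Its image under $\varphi_z$ is radial, and $\log((q\circ\varphi_z)/y^2)$ is subharmonic. Hence
$$\log q(z)\le\int\log q\,d\nu+2R .$$
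Since $\tilde\tau(z)\ge\int\tau\,\delta(z,\cdot)^2d\nu$, Jensen's inequality gives $\log\tilde\tau(z)\ge\int\log\tau\,d\nu-2R$. Combining the two estimates,
$$\log q(z)\le\log\tilde\tau(z)+4R-\int\psi\,d\nu. \tag{17}$$

If $\sigma=2m|_K$, take $R=1$ and $h=P[\sigma]-1$. Then $h\le1$, and (16) follows.

Suppose $\sigma$ is singular, and take $R=\log(e+\inf_I\sigma^*)$. We have
$$\int\psi\,d\nu\asymp\frac1R\int_{\mathbb T}\ \sum_{J\in\mathcal D,\ J\ni\xi}\frac{\delta_J(z)^{1+1/R}}{|J|}\,d\sigma(\xi).$$
Let $|\xi-z|\le e^R|I|$. Consider the arcs $J\ni\xi$ with $|J|=2^{-k}|I|$ and $0\le k\le R$. There are at least $R$ of them, and each satisfies
$$\delta_J(z)\gtrsim\frac{|J|\,y(z)}{|\xi-z|^2}\gtrsim e^{-3R}.$$
In particular $\delta_J(z)^{1/R}\gtrsim1$. It follows that
$$\int\psi\,d\nu\gtrsim\int_{|\xi-z|\le e^R|I|}\frac{y(z)}{|\xi-z|^2}\,d\sigma(\xi).$$

For $s\ge|I|$ we have $\sigma\{|\xi-z|\le s\}\lesssim s\inf_I\sigma^*$. So the omitted part of the Poisson integral is $O(e^{-R}\inf_I\sigma^*)=O(1)$. Thus
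$$\int\psi\,d\nu\ge cP[\sigma](z)-C .$$
The harmonic function $H=P[\log(e+\sigma^*)\,m]$ satisfies $H\ge1$ and $R\lesssim H(z)$. By (17), the function
$$h=cP[\sigma]-C_1H$$
satisfies $qe^h\le\tilde\tau$ for a sufficiently large constant $C_1\ge c$. Clearly $h>0$ implies $P[\sigma]>1$. Finally, $h$ is positive somewhere, because its boundary measure has a nonzero positive singular part. This proves (16).

**Step 3. $F$ is not maximal.**

Choose a smooth convex function $\chi$ that vanishes on $(-\infty,0]$ and satisfies $0<\chi(x)\le x$ for $x>0$. Then $u=\chi(h)$ is smooth, subharmonic, nonnegative and not identically zero. By (14) and (16),
$$\int y\,\Lambda(e^u-1)\,dA\le\int_{\{h>0\}}qe^h\,y\,d\lambda<\infty .$$
Hence there is a smooth Green potential $U\ge0$ with $\Delta U=-2\Lambda(e^u-1)$. The function $v=u-U$ satisfies
$$\Delta v\ge2\Lambda(e^u-1)\ge2\Lambda(e^v-1).$$

If $F$ were maximal, (H) would give $u\le U$. But the circular means of $U$ tend to $0$ at the boundary, while those of $u$ are nondecreasing and eventually positive. So $F$ is not maximal, and Theorem C is proved. ∎
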